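\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\MUR}{MU_{\R}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}

\title[Kervaire invariant one]{A short proof of the non-existence of elements of Kervaire invariant one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We reprove the theorem of Hill, Hopkins and Ravenel that $\theta_j\in\pi_{2^{j+1}-2}S^0$ does not exist for $j\ge7$. The proof uses their norm of Real bordism, but not the slice filtration, the slice differentials, or Shimomura's computation of the Adams--Novikov $2$-line.
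\end{abstract}

\maketitle

\section{Introduction}

Browder \cite{Br} proved that a framed manifold of Kervaire invariant one must have dimension $2^{j+1}-2$, and that there is one exactly when $h_j^2$ survives the Adams spectral sequence to an element $\theta_j$. Such elements exist for $j\le5$ (see \cite{BJM}) and, by work of Lin, Wang and Xu \cite{LWX}, for $j=6$. Hill, Hopkins and Ravenel \cite{HHR} settled all the other cases.

\begin{thm}\label{main}
If $j\ge7$, then $h_j^2\in\Ext_{\mathcal A}^{2,2^{j+1}}(\Z/2,\Z/2)$ represents no element of $\pi_{2^{j+1}-2}S^0$.
\end{thm}

This paper gives a shorter proof of their theorem.

\subsection{Outline of the argument}
Let $\rho$ be the regular representation of $C_8$, and let $R=N_{C_2}^{C_8}\MUR$ be the norm of Real bordism. In \S\ref{sec:per} we choose a class $D\in\pi^{C_8}_{25\rho}R$ and set $E=D^{-1}R$. This spectrum has three properties.

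\begin{thm}[Gap Theorem]\label{gap}
For every integer $l$, $\pi^{C_8}_{l\rho-2}E=0$.
\end{thm}

\begin{thm}[Periodicity Theorem]\label{per}
There is an equivalence of $C_8$-spectra $S^{256-7\rho}\wedge E\simeq E$.
\end{thm}

\begin{thm}[Detection Theorem]\label{det}
If $j\ge3$ and $\theta\in\pi_{2^{j+1}-2}S^0$ is represented by $h_j^2$, then $\theta$ has non-zero image in $\pi^{C_8}_{2^{j+1}-2}E$.
\end{thm}

Theorem~\ref{main} follows. Indeed, for $j\ge7$ write $2^{j+1}=256m$. Then
\[
\pi^{C_8}_{256m-2}E\cong\pi^{C_8}_{7m\rho-2}E=0 .
\]

\subsection{Relation to earlier work}
The three-part strategy is that of \cite{HHR}, which builds on Ravenel's work at odd primes \cite{Ra}. Also taken from \cite{HHR} are the spectrum $R$, its filtration by monomial ideals, the statement of the Reduction Theorem (due for $C_2$ to Hu and Kriz \cite{HK}), the orbit space argument behind the gap, the use of norms to combine periodicities, and the Lubin--Tate group as a detector. The proof in \cite{HHR}, and the accounts of it in \cite{HHRb,Mi}, rest on the slice spectral sequence, as do the recent periodicity theorems of \cite{DHL}. Three steps are done differently here.

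First, the Reduction Theorem identifies a quotient $Q$ of $R$ with $\HZ$. We show that a class of least degree in the kernel on geometric fixed points would lift to $R$, where there is nothing for it to lift to. The argument is the same for every subgroup. It needs no slice tower, no converse to the Slice Theorem, and no formulas for the generators.

Second, each periodicity class is constructed from a single cofibre sequence and a connectivity estimate. This replaces the $RO(G)$-graded slice spectral sequence and its differentials. The class $\beta$ with which the construction starts occurs in \cite[\S7]{HHR} for a different purpose. The resulting periodicity holds for $E$ itself, so we need not compare fixed points with homotopy fixed points.

Third, what detection requires about the Adams--Novikov $2$-line is proved directly, by counting degrees of polynomials over $\Z/4$. The result, Lemma~\ref{beta}, is a special case of the computations of \cite{MRW,Sh}. The idea of studying this line through elliptic curves with an isogeny is due to Behrens \cite{Be}. Behrens and Ormsby \cite{BO}, using formulas of Mahowald and Rezk \cite{MR}, showed that $3$-isogenies suffice at the prime $2$.

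We take as given the general formalism of equivariant spectra and norms listed in \S\ref{sec:found}. Its multiplicative part was first worked out in the appendices of \cite{HHR} and is now standard. No result of \cite[\S\S3--11]{HHR} is assumed.

\subsection{Summary of the contents}
Sections \ref{sec:eq} and \ref{sec:mu} contain the preliminaries and the construction of $Q$. The Reduction, Gap, Periodicity and Detection Theorems are proved, in that order, in \S\S\ref{sec:red}--\ref{sec:det}.

\section{Equivariant stable homotopy theory}\label{sec:eq}

Everything is localized at $2$, all constructions are derived, and ``odd'' means a unit of $\Z_{(2)}$. The group $G$ is a non-trivial cyclic $2$-group of order $g$, with generator $\gamma$, regular representation $\rho=\rho_G$ and sign representation $\sigma=\sigma_G$. We write $\pi^u_*$ for underlying homotopy groups and $\HZ$ for the Eilenberg--Mac~Lane spectrum of the constant Mackey functor $\Z_{(2)}$.

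\subsection{Standard facts}\label{sec:found}
We use the following, together with the Wirthm\"uller isomorphism.

\emph{Geometric fixed points} \cite{MM}. The functors $\Phi^H$ are symmetric monoidal, preserve colimits, send $S^V$ to $S^{V^H}$, and jointly detect equivalences. The group $H$ acts trivially on $\Phi^HX$. For $H\ne1$ one has $\pi_n\Phi^HX=\pi^H_n(S^{\infty\sigma_H}\wedge X)$. If $X$ is contractible on the proper subgroups of $H$, then
\begin{equation}\label{geo}
\pi^H_VX\cong\pi_{\dim V^H}\Phi^HX .
\end{equation}

\emph{Norms} (\cite[\S2]{HHR}; for other treatments see \cite{ABG}, \cite[\S9]{BH} and \cite{LLP}). The functor $N_K^H$ is symmetric monoidal, preserves filtered colimits and connective spectra, and sends $S^V$ to $S^{\ind V}$. It obeys the distributive law for wedges and the double coset formula, and $\Phi^HN_K^H\simeq\Phi^K$ as monoidal functors. On commutative rings it is left adjoint to restriction. So if $T$ is a commutative $H$-ring, a class in $\pi^K_VT$ has a norm in $\pi^H_{\ind V}T$. Its underlying class is, up to sign, a product of conjugates.

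\emph{Real bordism} (\cite{Ar,HK}, \cite[Appendix B]{HHR}). The spectrum $\MUR$ is a connective commutative $C_2$-ring with underlying ring $MU$ and geometric fixed points $MO$. It has a Real orientation, which induces the usual orientations of both. For an $\MUR$-algebra $T$, the ring $T^\star((\mathbf{CP}^\infty)^n)$ is a power series ring on the orientation classes. Hence the coefficients of the formal group law, and of any change of Real orientation, lie in $\bigoplus_i\pi^{C_2}_{i\rho_{C_2}}T$.

\subsection{Two elementary computations}

\begin{lem}\label{conn}
If the $G$-spectrum $X$ is connective, then $\pi_n^G(S^{q\sigma}\wedge X)\to\pi_n\Phi^GX$ is bijective for $n<q$ and surjective for $n=q$.
\end{lem}

\begin{proof}
The quotient $S^{\infty\sigma}/S^{q\sigma}$ has cells only in dimensions greater than $q$.
\end{proof}

\begin{lem}\label{hz}
Let $i$ be any integer.
\begin{enumerate}
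\item[(i)] The restriction $\pi^G_{i\rho}\HZ\to\pi^u_{ig}\HZ$ is injective, and $\pi^G_{i\rho-2}\HZ=0$.
\item[(ii)] The group $\pi_n\Phi^G\HZ$ is $\Z/2$ for even $n\ge0$, and zero otherwise. For even $q>0$, a class in $\pi_q^G(S^{q\sigma}\wedge\HZ)$ with non-zero image in $\pi_q\Phi^G\HZ$ has odd underlying degree.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear for $i=0$, and holds for $i<0$ by connectivity. For $i>0$ we have $\pi^G_{i\rho-n}\HZ=\tilde H^n(S^{i\rho}/G;\Z_{(2)})$. The unit sphere of $i(\rho-1)$ has connected orbit space, and $S^{i\rho}/G$ is its $(i+1)$-fold suspension. So these groups vanish for $n\le2$.

For (ii), the complex of invariant reduced cellular chains of $S^{\infty\sigma}$ is
\[
\Z\xleftarrow{\,2\,}\Z\xleftarrow{\,0\,}\Z\xleftarrow{\,2\,}\cdots .
\]
That of $S^{q\sigma}$ is its truncation in degree $q$. For even $q$ the top generator is the fundamental class.
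\end{proof}

\section{The complex cobordism spectrum}\label{sec:mu}

Let $R=R_G=N_{C_2}^G\MUR$. Its underlying ring is $MU^{\wedge g/2}$. Let $x_0$ be the orientation coming from the first factor, and put $x_j=\gamma^jx_0$. Then $x_0,\dots,x_{g/2-1}$ are the orientations of the factors, and $x_{g/2}=-[-1](x_0)$. By Quillen's theorem \cite{Qu}, $\pi^u_*R$ carries the universal formal group law with $g/2-1$ further strict coordinates $x_1,\dots,x_{g/2-1}$.

\subsection{Geometric fixed points}
Let $1\ne H\subset G$ have index $m$. The restriction of $R$ to $H$ is $R_H^{\wedge m}$, so $\Phi^HR=MO^{\wedge m}$. This ring has orientations $x'_0,\dots,x'_{m-1}$. Let
\[
\varphi_H:\pi^u_{2*}R\longrightarrow\pi_*\Phi^HR
\]
be the ring homomorphism that classifies its formal group law and sends $x_j$ to $x'_{j\bmod m}$ for $0\le j<g/2$. Since $-[-1](x)=x$ over $\pi_*MO$, this rule holds for all $j$. Thus $\varphi_H$ is $H$-invariant.

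By Thom and Quillen \cite{Qu}, $\pi_*MO^{\wedge m}$ is generated by the coefficients of the formal group law and of the changes of orientation. So $\varphi_H$ is onto. Moreover $\pi_*MO^{\wedge m}$ is polynomial over $\Z/2$, with $m-1$ generators in degree $i$ if $i+1$ is a power of $2$, and $m$ generators otherwise.

\begin{lem}\label{lift}
Every $r\in\pi^u_{2i}R$ underlies a class $\bar r\in\pi^{C_2}_{i\rho_{C_2}}R$ such that
\[
\Phi^HN_{C_2}^H(\gamma^j\bar r)=\varphi_H(\gamma^jr)
\]
for all $j$ and all $H\ne1$.
\end{lem}

\begin{proof}
Write $r$ as a polynomial in the coefficients of the formal group law and of $x_1,\dots,x_{g/2-1}$. Let $\bar r$ be the same polynomial in the corresponding Real coefficients. Then $\Phi^{C_2}\bar r=\varphi_{C_2}(r)$. As $\varphi_{C_2}$ commutes with $\gamma$, this proves the case $H=C_2$.

In general, $\Phi^HN_{C_2}^H(\gamma^j\bar r)$ is the image of $\Phi^{C_2}(\gamma^j\bar r)$ under the ring map
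\[
\psi:MO^{\wedge g/2}=\Phi^{C_2}R\simeq\Phi^HN_{C_2}^HR\longrightarrow\Phi^HR=MO^{\wedge m}
\]
induced by the counit. By the triangle identity, $\psi$ is the identity on the first $m$ factors. By naturality of the counit, it is invariant under $\gamma^m\in H$. Hence $\psi\varphi_{C_2}=\varphi_H$.
\end{proof}

\subsection{Algebra generators}

\begin{lem}[{cf.\ \cite[\S5]{HHR}}]\label{gens}
There are classes $r_i\in\pi^u_{2i}R$ such that
\[
\pi^u_*R=\Z_{(2)}[\gamma^jr_i: i\ge1,\ 0\le j<g/2],
\]
and such that $\varphi_G(r_i)=0$ whenever $i+1$ is a power of $2$.
\end{lem}

\begin{proof}
Let $m_i$ be the coefficients of the logarithm for $x_0$. The underlying homology of $R$ is polynomial on the $\gamma^jm_i$ with $0\le j<g/2$. Its indecomposables in degree $2i$ are therefore free of rank one over
\[
\Lambda_i=\Z_{(2)}[\gamma]/(\gamma^{g/2}-(-1)^i).
\]
The ring $\pi^u_*R$ is polynomial over $\pi_*MU$ on the coefficients of $x_1,\dots,x_{g/2-1}$, which are $\pm(\gamma^jm_i-m_i)$ modulo decomposables. By Milnor's theorem on $\pi_*MU$ \cite[\S3.1]{Green}, its indecomposables in degree $2i$ thus form a submodule of $\Lambda_i$. The index is $2$ if $i+1$ is a power of $2$, and $1$ otherwise. In the first case $i$ is odd, so $\Lambda_i$ is a discrete valuation ring. In both cases, then, the submodule is free of rank one. Let $r_i$ lift a generator.

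The classes $\varphi_G(r_i)$ generate $\pi_*MO$. If $i+1$ is a power of $2$, then $\pi_iMO$ consists of decomposables. We can therefore subtract a polynomial in $r_1,\dots,r_{i-1}$ from $r_i$ to make $\varphi_G(r_i)=0$.
\end{proof}

\subsection{The quotient $Q$}\label{sec:Q}
Let $S^0[S^V]=\bigvee_{n\ge0}S^{nV}$ be the free associative algebra on $S^V$. Since $R$ is commutative, the classes $\bar r_i$ give a map of associative algebras
\[
A=N_{C_2}^G\Big(\bigwedge_{i\ge1}S^0[S^{i\rho_{C_2}}]\Big)\longrightarrow R .
\]
By the distributive law, $A$ is a wedge of spheres indexed by the monomials in the $\gamma^jr_i$. An orbit of monomials with stabilizer $K$ contributes a summand
\begin{equation}\label{cell}
G_+\wedge_KS^{l\rho_K},\qquad K\ne1,\quad l\ge0 .
\end{equation}
The restriction of $A$ to any $H\ne1$ has the same form.

For even $w$, let $A_w$ be the wedge of the summands of dimension $l|K|=w$. Let $A_{\ge w}$ be the ideal formed by those of dimension at least $w$. Then $A_0=S^0$, and $A$ acts on $A_{\ge w}/A_{\ge w+2}=A_w$ through the augmentation $A\to S^0$. Put
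\[
Q=R\wedge_AS^0,\qquad J_w=R\wedge_AA_{\ge w}.
\]
Then $J_0=R$ and $R/J_2=Q$, and there are cofibre sequences
\begin{equation}\label{filt}
J_{w+2}\to J_w\to Q\wedge A_w .
\end{equation}
The spectra $R$ and $A$ are connective, and the $G$-cells of $A_{\ge w}$ have dimension at least $w/g$. So for fixed $H$ and $V$,
\begin{equation}\label{conv}
\pi^H_VJ_w=0\quad\text{for $w$ large.}
\end{equation}

By Lemma~\ref{gens}, the spectrum underlying $Q$ is $H\Z_{(2)}$. In particular, each $R/J_w$ has underlying homotopy only in even degrees. The restriction maps of $Q$ define a map of Mackey functors $\underline\pi_0Q\to\underline\Z_{(2)}$. Since $Q$ is connective, we obtain a map
\[
f:Q\to\HZ
\]
which preserves the unit and is an underlying equivalence.

\begin{lem}\label{phiQ}
Let $1\ne H\subset G$.
\begin{enumerate}
\item[(i)] The group $\pi_n\Phi^HQ$ is $\Z/2$ for even $n\ge0$, and zero otherwise.
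\item[(ii)] The map $\pi_n\Phi^HR\to\pi_n\Phi^HQ$ is zero for $n>0$.
\item[(iii)] Let $q\ge2$ be a power of $2$, and form the cofibre sequence of $R$-modules
\[
S^{(q-1)\rho}\wedge R\xrightarrow{N_{C_2}^G\bar r_{q-1}}R\longrightarrow M .
\]
There is a class $\beta\in\pi_q\Phi^GM$ with boundary $1\in\pi_0\Phi^GR$. The map $R\to Q$ extends over $M$ in such a way that $\beta$ has non-zero image in $\pi_q\Phi^GQ$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=[G:H]$. The algebra $\Phi^HA$ is the smash product of copies of $S^0[S^i]$, indexed by $i\ge1$ and $0\le j<m$. By Lemma~\ref{lift} their generators map to $y_{i,j}=\varphi_H(\gamma^jr_i)$. So $\Phi^HQ$ is the smash product, over $\Phi^HR$, of the cofibres $\Phi^HR/y_{i,j}$.

Since $\varphi_H$ is onto and $H$-invariant, the $y_{i,j}$ generate $\pi_*\Phi^HR$. Choose a set of polynomial generators from among them. This leaves over exactly one $y_{i,j}$ in each of the degrees $1,3,7,\dots$.

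The quotient of $\Phi^HR$ by the chosen generators has homotopy $\Z/2$, concentrated in degree $0$. This proves (ii). Now divide by the remaining elements one at a time. Each has odd degree, so it acts as zero on the homotopy obtained so far, which lies in even degrees. The Poincar\'e series of $\pi_*\Phi^HQ$ is therefore $\prod_{n\ge1}(1+t^{2^n})=1/(1-t^2)$. This proves (i).

In (iii), $\beta$ exists because $y=\varphi_G(r_{q-1})$ is zero. The class $N_{C_2}^G\bar r_{q-1}$ comes from a summand of $A_{\ge2}$, which gives the extension $M\to Q$. On geometric fixed points this is the evident map
\[
\Phi^GR/y\longrightarrow(\Phi^GR/y)\wedge_{\Phi^GR}T,
\]
where $T$ is the quotient of $\Phi^GR$ by all the other $y_{i,0}$. The image of $\beta$ has boundary $1\in\pi_0T=\Z/2$, so it is non-zero.
\end{proof}

\section{The Reduction Theorem}\label{sec:red}

\begin{thm}[Reduction Theorem]\label{red}
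The map $f:Q\to\HZ$ is an equivalence.
\end{thm}

\begin{proof}
We show by induction on $H\subset G$ that $f$ is an $H$-equivalence. This is known for $H=1$. Let $H\ne1$, and assume the result for its proper subgroups. Then \eqref{geo} applies to the cofibre $C$ of $f$.

By Lemmas \ref{hz}(ii) and \ref{phiQ}(i), the source and target of $\pi_n\Phi^Hf$ have the same finite order. So it is enough to prove that these maps are injective. Suppose not, and let $\alpha$ be a non-zero element of the kernel, of least degree $n$. Then $n$ is even, and it is positive because $f$ preserves the unit. By minimality,
\begin{equation}\label{min}
\pi_i\Phi^HC=0\qquad(i<n).
\end{equation}
Put $V=(n-1)\rho_H+1$, so that $\dim V^H=n$ and $\dim V$ is odd. The class $\alpha$ is the boundary of an element of $\pi_{n+1}\Phi^HC\cong\pi^H_{V+1}C$. Hence $\alpha=\Phi^H\tilde\alpha$ for some $\tilde\alpha\in\pi^H_VQ$. We will lift $\tilde\alpha$ to $R$.

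We claim that for $w\ge2$, restriction to underlying homotopy is injective on $\pi^H_{V-1}(Q\wedge A_w)$. A summand $H_+\wedge_KS^{l\rho_K}$ of $A_w$ has $K\ne1$ and $l\ge1$. It contributes the group
\[
\pi^K_{i\rho_K}Q,\qquad i=(n-1)[H:K]-l .
\]
By Lemma~\ref{hz}(i), it suffices to show that $f$ is injective on this group. If $K\ne H$, this is the induction hypothesis. If $K=H$, then $i+1<n$, so $\pi^H_{i\rho_H+1}C=0$ by \eqref{geo} and \eqref{min}. This proves the claim.

Suppose now that $\tilde\alpha$ has been lifted to $R/J_w$. By \eqref{filt}, the obstruction to lifting it to $R/J_{w+2}$ lies in $\pi^H_{V-1}(Q\wedge A_w)$. The underlying class of the obstruction is the boundary of an element of $\pi^u_{\dim V}(R/J_w)$. That group is zero because $\dim V$ is odd. By the claim, the obstruction vanishes.

Thus $\tilde\alpha$ lifts to every $R/J_w$, and so to $R$ by \eqref{conv}. It follows that $\alpha$ lifts to $\pi_n\Phi^HR$. This contradicts Lemma~\ref{phiQ}(ii).
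\end{proof}

\section{The Gap Theorem}

\begin{prop}\label{gapR}
For every integer $l$, $\pi^G_{l\rho-2}R=0$.
\end{prop}

\begin{proof}
By Theorem~\ref{red} and \eqref{cell}, the group $\pi^G_{l\rho-2}(Q\wedge A_w)$ is a sum of groups $\pi^K_{i\rho_K-2}\HZ$ with $K\ne1$. These vanish by Lemma~\ref{hz}(i). By \eqref{filt}, every map $J_w\to R$ is therefore onto on $\pi^G_{l\rho-2}$. Now apply \eqref{conv}.
\end{proof}

For any $D\in\pi^G_{25\rho}R$, the spectrum $D^{-1}R$ is a sequential colimit of the spectra $S^{-25n\rho}\wedge R$. So Proposition~\ref{gapR} implies Theorem~\ref{gap}.

\section{The Periodicity Theorem}\label{sec:per}

\subsection{Construction of periodicity classes}

\begin{prop}\label{U}
Let $t\in\pi^u_{2c}R$ satisfy $\varphi_G(t)=0$, and put $d=N_{C_2}^G\bar t\in\pi^G_{c\rho}R$. If $q\ge c+2$ is a power of $2$, then there is a class
\[
U\in\pi^G_{c\rho+q-q\sigma}R
\]
whose underlying class is an odd multiple of that of $d$.
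\end{prop}

\begin{proof}
Take $M$ and $\beta$ as in Lemma~\ref{phiQ}(iii). By Lemma~\ref{conn}, $\beta$ lifts to a class $\tilde\beta\in\pi_q^G(S^{q\sigma}\wedge M)$. By Theorem~\ref{red}, the image of $\beta$ in $\pi_q\Phi^G\HZ$ is non-zero. So by Lemma~\ref{hz}(ii), the class underlying $\tilde\beta$ is an odd element of $\pi^u_0M=\Z_{(2)}$.

Consider the product $d\tilde\beta\in\pi_q^G(S^{q\sigma-c\rho}\wedge M)$. The obstruction to lifting it along $R\to M$ lies in
\[
\pi^G_{q-1}\big(S^{q\sigma}\wedge S^{(q-1-c)\rho}\wedge R\big)\cong\pi_c\Phi^GR .
\]
This isomorphism is Lemma~\ref{conn}, which applies because $q-1-c\ge0$. Since $\beta$ has boundary $1$, the isomorphism carries the obstruction to $\Phi^Gd=\varphi_G(t)=0$.

Let $U$ be a lift of $d\tilde\beta$. The map $\pi^u_{cg}R\to\pi^u_{cg}M$ is bijective because $c<q-1$. So $U$ has the stated underlying class.
\end{proof}

\subsection{The spectrum $E$}\label{sec:E}
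From now on $G=C_8$. Let $H\subset G$ have order $h=2$, $4$ or $8$, and give it the generator $\gamma^{8/h}$. Put $c_H=2^{8/h}-1$, which is $15$, $3$ or $1$ respectively.

In $\pi^u_*R_H$, let $t_H$ be the coefficient of $x_0^{c_H+1}$ in the power series expressing $\gamma^{8/h}x_0$ in terms of $x_0$. The homomorphism $\pi^u_{2*}R_H\to\pi_*\Phi^HR_H$ of \S\ref{sec:mu} identifies these two coordinates, so it kills $t_H$. Proposition~\ref{U}, applied to $R_H$ with $q=32$, therefore gives classes
\[
d_H=N_{C_2}^H\bar t_H\in\pi^H_{c_H\rho_H}R_H,\qquad
U_H\in\pi^H_{c_H\rho_H+32(1-\sigma_H)}R_H ,
\]
with $\Phi^Hd_H=0$. Map them to $R$ by the unit $R_H\to R$ of the norm adjunction, and define
\[
D=\prod_{H\ne1}(N_H^Gd_H)^{h/2},\qquad
U=\prod_{H\ne1}(N_H^GU_H)^{h/2},\qquad E=D^{-1}R .
\]
The degree of $D$ is $(15+2\cdot3+4\cdot1)\rho=25\rho$. If $H'\subset H$ has index $2$, then $\ind_H^G(1-\sigma_H)=2\R[G/H]-\R[G/H']$. The sum $\sum_{H\ne1}\frac h2\ind_H^G(1-\sigma_H)$ therefore telescopes to $8-\rho$. So $U$ has degree
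\[
25\rho+32(8-\rho)=256-7\rho .
\]

\begin{proof}[Proof of Theorem~\ref{per}]
The class underlying $U$ is an odd multiple of that underlying $D$. So multiplication by $U$ is an underlying equivalence $S^{256-7\rho}\wedge E\to E$. For $H\ne1$, the double coset formula shows that $d_H$ divides the restriction of $D$ to $H$. Hence $\Phi^HD=0$, and $\Phi^HE$ is contractible. Multiplication by $U$ is thus an equivalence on all geometric fixed points.
\end{proof}

\section{The Detection Theorem}\label{sec:det}

Fix $j\ge3$ and put $k=2^j$. Write $L=MU_*$, $\Gamma=MU_*MU$ and $\Ext^s(M)=\Ext^{s,2k}_\Gamma(L,M)$. Let $v_1,v_2\in L$ be the coefficients of $x^2$ and $x^4$ in $[2](x)$. Let $b\in\Gamma$ be the coefficient of $x^2$ in the universal strict isomorphism. Then $b$ is primitive, the sequence $2,v_1,v_2$ is regular, and
\begin{equation}\label{etaR}
\eta_Rv_1\equiv v_1,\qquad \eta_Rv_2\equiv v_2+v_1b^2+v_1^2b\pmod2 .
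\end{equation}
Let $\delta:\Ext^1(L/2)\to\Ext^2(L)$ be the Bockstein. We defer the proof of the following statement to \S\ref{sec:2line}.

\begin{prop}\label{2line}
Every element of $\Ext^2(L)$ is $\delta(y)$ for a cocycle $y\in\Gamma/2$ satisfying $y\equiv\varepsilon b^k$ modulo $(v_1,v_2)^2$, with $\varepsilon\in\{0,1\}$.
\end{prop}

\subsection{The Lubin--Tate group}
Let $\cO=\Z_2[\zeta]$, where $\zeta$ is a primitive eighth root of unity, and let $\varpi=\zeta-1$. Lubin and Tate \cite{LT} construct a formal group law $F$ over $\cO$ with an action of the ring $\cO$, such that $[a]'(0)=a$ and $[\varpi](x)\equiv x^2\bmod\varpi$. If $a$ has valuation $n$, then $[a](x)$ modulo $\varpi$ has leading term $x^{2^n}$. Now $\zeta^{8/h}-1$ has valuation $8/h$, and $2$ has valuation $4$. Therefore
\begin{equation}\label{lt}
[\zeta^{8/h}](x)\equiv x+x^{c_H+1}+\cdots,\qquad [2](x)\equiv x^{16}+\cdots\pmod\varpi .
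\end{equation}

Let $G$ act $\cO$-linearly on $\cO[u^{\pm1}]$, where $|u|=2$, by $\gamma u=\zeta u$. Let
\[
\chi:\pi^u_*R\to\cO[u^{\pm1}]
\]
classify the law $u^{-1}F(ux,uy)$ with the coordinates $x_i=(\zeta^iu)^{-1}[\zeta^i](ux)$, for $0\le i\le3$. The same formula gives $x_4=-[-1](x_0)$, since $\zeta^4=-1$. Replacing $u$ by $\zeta u$ and $x$ by $x_1$ turns $x_i$ into $x_{i+1}$. So $\chi$ is equivariant.

By \eqref{lt}, modulo $\varpi$ we have
\begin{equation}\label{chi}
\chi(t_H)\equiv u^{c_H},\qquad\chi(v_1)\equiv\chi(v_2)\equiv0 .
\end{equation}
The class underlying $D$ is, up to sign, a product of conjugates of the $t_H$. So $\chi$ sends it to a unit, and $\chi$ extends to $\pi^u_*E$.

\subsection{Proof of Theorem~\ref{det}}
The groups $\Ext_\Gamma^{0,2k-2}(L,L)$ and $\Ext_\Gamma^{1,2k-1}(L,L)$ vanish. So $\theta$ has Adams--Novikov filtration at least $2$. Let $\vartheta\in\Ext^2(L)$ represent it in filtration $2$, and write $\vartheta=\delta(y)$ as in Proposition~\ref{2line}. The Thom map $MU\to H\Z/2$ carries $\vartheta$ to $h_j^2$.

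We first show that $\varepsilon=1$. The ideal $I=(2,v_1,v_2)$ is invariant. Lift $y$ to $\varepsilon b^k+y'$ with $y'\in I^2\Gamma$. In the cobar complex, $dy'$ is divisible by $2$ and lies in $I^2(\Gamma\otimes_L\Gamma)$. By regularity, $dy'/2$ lies in $I(\Gamma\otimes_L\Gamma)$. Hence $\vartheta$ is represented by a cocycle congruent modulo $I$ to
\[
\varepsilon\,d(b^k)/2\equiv\varepsilon\,b^{k/2}\otimes b^{k/2}.
\]
The Thom map kills $I$ and sends $b$ to $\xi_1^2$. It thus sends $\vartheta$ to $\varepsilon h_j^2$, and so $\varepsilon=1$.

Next we compare spectral sequences. Let $C^\bullet(G;R)$ be the cosimplicial commutative ring whose totalization is $R^{hG}$. The ring $MU^{\wedge(\bullet+1)}$ is the free cosimplicial commutative ring on $MU$ in degree $0$. So the inclusion of the first factor $MU\to R$ extends to cosimplicial maps
\[
MU^{\wedge(\bullet+1)}\to C^\bullet(G;R)\to C^\bullet(G;E).
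\]
These map the Adams--Novikov spectral sequence to the homotopy fixed point spectral sequence of $E$, compatibly with the unit. In cosimplicial degree $1$, evaluation at $\gamma$ gives the map $\Gamma\to\pi^u_*R$ that classifies the change from $x_0$ to $x_1$. It sends $b$ to $t_G$, up to sign.

Follow this comparison by $\chi$. Since $8$ divides $k$, the group $G$ acts trivially on $\cO u^k$. So $y$ maps to a homomorphism $G\to\cO u^k/2$. By \eqref{chi}, its value on $\gamma$ is $u^k$ modulo $\varpi$, so it is non-zero. The Bockstein $H^1(G;\cO/2)\to H^2(G;\cO)$ is injective, because $H^1(G;\cO)=0$. Therefore $\vartheta$ has non-zero image in $H^2(G;\pi^u_{2k}E)$.

A differential hitting this image would have to start in $H^0(G;\pi^u_{2k-1}E)$, which is zero. So $\theta$ is non-zero in $\pi_{2k-2}E^{hG}$. The unit of $E^{hG}$ factors through $E^G$, so $\theta$ is non-zero in $\pi^G_{2k-2}E$. \qed

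\subsection{The Adams--Novikov $2$-line}\label{sec:2line}
Let $\nu$ be the $2$-adic valuation. For an integer $e>k/3$ put $p_e=3e-k$, and call $e$ \emph{admissible} if $p_e=2^{\nu(e)}$. For admissible $e$, the congruences \eqref{etaR} show that
\[
z_e=\frac{v_2^e}{2v_1^{p_e}}\quad\text{belongs to}\quad Z=\Ext^0\big(L/(2^\infty,v_1^\infty)\big).
\]

\begin{lem}\label{beta}
The elements $z_e$ span $Z$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{2line}, assuming Lemma~\ref{beta}]
The higher Ext groups vanish rationally, so $\Ext^2(L)\cong\Ext^1(L/2^\infty)$. There is an exact sequence
\[
Z\to\Ext^1(L/2^\infty)\to\Ext^1(v_1^{-1}L/2^\infty).
\]
By the change of rings theorem at height one (see \cite[Chapters 5 and 6]{Green}), evaluation on the multiplicative group identifies the last term with $H^1(\Z_2^\times;\Q_2/\Z_2)$. Here $a\in\Z_2^\times$ acts by $a^k$. As $5^k-1$ acts surjectively and $k$ is even, this group is $\Z/2$, detected by the value of a cocycle on $-1$. On that automorphism $b\equiv v_1\bmod2$, so $v_1^{k-1}b/2$ maps to the generator.

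Hence $\Ext^2(L)$ is spanned by the Bocksteins of $v_1^{k-1}b$ and of the cocycles
\[
\left(\frac{(v_2+v_1b^2+v_1^2b)^{e/p_e}-v_2^{e/p_e}}{v_1}\right)^{p_e},\qquad e\text{ admissible}.
\]
The integer $e/p_e$ is odd. If it is at least $3$, the cocycle lies in $(v_1,v_2)^2$, as does $v_1^{k-1}b$. If it is $1$, then $p_e=k/2$ and the cocycle is $b^k+(v_1b)^{k/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{beta}]
We evaluate on the curve
\[
\cC(a_1,a_3):\quad y^2+a_1xy+a_3y=x^3
\]
over $B=\Z_{(2)}[a_1,a_3]$. Its formal group has $v_1=-a_1$ and $v_2=-7a_3$. For the formulas on Weierstrass equations used below, see \cite[III.1, IV.1]{Si}.

Put $\tau=a_3/a_1^3$. An element $z\in Z$ with $4z=0$ takes the value $a_1^kP(\tau)/4$, for a polynomial $P\in(\Z/4)[\tau]$. This polynomial is well defined up to polynomials of degree at most $k/3$, which we call \emph{negligible}. For $z_e$ it is $2\tau^e$.

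If $z\ne0$, then $P$ is not negligible. Indeed, some multiple of $z$ has the form $v/(2v_1^n)$ with $n>0$ and with $v$ non-zero and invariant modulo $(2,v_1)$. By the invariant prime ideal theorem \cite[Theorem 4.3.2]{Green}, $v$ is a power of $v_2$ modulo $(2,v_1)$. So this multiple has non-zero value.

We will show that, for $z\ne0$, the leading term of $P$ is $2\tau^e$ with $e$ admissible. Induction on the degree then shows that the $z_e$ span the $4$-torsion of $Z$. In particular $Z$ has no element of order $4$, and the lemma follows.

We use the invariance of $z$ in the following form. Suppose that the formal groups of $\cC(a_1,a_3)$ and $\cC(a_1',a_3')$ are strictly isomorphic over a $B$-algebra $B'$ that is free as a $B$-module. Then $a_1'^{\,k}P(\tau')-a_1^kP(\tau)$ has no pole along $a_1=0$; that is, it lies in $B'/4\subset(B'/4)[a_1^{-1}]$.

\smallskip
\emph{Step 1: changes of coordinates.}
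The discriminant is $\Delta=a_3^3(a_1^3-27a_3)$. Modulo $4$ it equals $a_1^{12}X$, where $X=\tau^4+\tau^3$. Up to a negligible polynomial, write
\[
P=\sum_{12d>k}c_dX^d+P_0 ,
\]
where $P_0$ involves only powers $\tau^e$ with $e>k/3$ and $4\nmid e$. The least integer $e_0>k/3$ has $p_{e_0}\in\{1,2\}$ and is admissible. We claim that $P_0$ is $0$ or $2\tau^{e_0}$.

The substitution $(x,y)\mapsto(x+r,\,y+sx+t)$ turns $\cC(a_1,a_3)$ into the curve $\cC(a_1+2s,\,a_3+a_1r+2t)$, provided that
\[
3r=s^2+a_1s,\qquad 3r^2=a_3s+a_1t+a_1rs+2st,\qquad r^3=t^2+a_3t+a_1rt .
\]
Let $B'$ be the quotient of $B[r,s,t]$ by these relations. It is finite modulo $(2,a_1,a_3)$, so it is a graded complete intersection, free over $B$. It has the $\mathbb F_4$-point $a_1=0$, $a_3=r=s=1$, $t^2+t=1$. Hence no monomial in $a_3,r,s$ vanishes modulo $(2,a_1)$.

The substitution fixes $\Delta$, and fixes $a_1^2$ modulo $4$. It therefore fixes each $a_1^kX^d$. So the change in $a_1^kP_0$ has no pole. We examine the change in each term $a_1^k\tau^e=a_3^e/a_1^{p_e}$.

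Modulo $2$ the change is $((a_3+a_1r)^e-a_3^e)/a_1^{p_e}$, whose pole has order exactly $p_e-2^{\nu(e)}$. This order is $0$ for $e=e_0$. For $e>e_0$ with $4\nmid e$, the orders are distinct and at least $4$. It follows that $P_0=c\tau^{e_0}+2P_1$, where $P_1$ involves only exponents $e>e_0$.

Modulo $4$, the change in the $e_0$-term does have a pole. Its leading term is
\[
2sa_3^{e_0}/a_1^2\quad\text{if }p_{e_0}=1,\qquad\qquad
2ra_3^{e_0-1}/a_1\quad\text{if }p_{e_0}=2 .
\]
Neither can cancel a pole of order at least $4$. So $2P_1=0$, and then $c$ is even. This proves the claim. Subtracting $z_{e_0}$ if necessary, we find that $\sum c_dX^d$ is itself the polynomial of an element of $Z$.

\smallskip
\emph{Step 2: the $3$-isogeny.}
By V\'elu's formulas \cite{Ve}, the quotient of $\cC(a_1,a_3)$ by the subgroup of order $3$ generated by $(0,0)$ is
\[
y^2+a_1xy+a_3y=x^3-5a_1a_3x-a_1^3a_3-7a_3^2 .
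\]
The isogeny has coefficients in $B$ and preserves the invariant differential. So it induces a strict isomorphism of formal groups. Adjoin $\omega$ with $\omega^2+\omega+1=0$, and put $\lambda=1+2\omega$, so that $\lambda^2=-3$. The substitution with
\[
r=-a_1^2/3,\qquad s=\omega a_1,\qquad t=(1+3\omega)a_3+(1-\omega)a_1^3/9
\]
turns the quotient curve into $\cC(\lambda a_1,\lambda^3(a_1^3/27-a_3))$.

Modulo $4$, passing to this curve fixes $a_1^k$ and replaces $\tau$ by $-1-\tau$. So it replaces $X=\tau^3(\tau+1)$ by $Y=\tau(\tau+1)^3$. We conclude that $\sum c_d(X^d-Y^d)$ is negligible. Now
\[
X^d-Y^d=(\tau^2+\tau)^d\big(\tau^{2d}-(\tau+1)^{2d}\big).
\]
Write $d=2^nm$ with $m$ odd. The least $i>0$ with $\binom{2d}{i}\not\equiv0\bmod4$ is $2^n$, and the least with $\binom{2d}{i}$ odd is $2^{n+1}$. So the degree of $c_d(X^d-Y^d)$ is
\[
2^n(4m-1)\quad\text{if $c_d$ is odd},\qquad\qquad
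2^{n+1}(2m-1)\quad\text{if }c_d=2 .
\]
The odd parts of these numbers are $3$ and $1$ modulo $4$ respectively. So different values of $d$ give different degrees, and each degree must be at most $k/3$. For $c_d\ne0$ this gives
\[
0<12d-k\le3\cdot2^n\quad\text{if $c_d$ is odd},\qquad
0<12d-k\le6\cdot2^n\quad\text{if }c_d=2 .
\]
If $k\le2^{n+2}$, then $12d-k\ge8\cdot2^n$, which is impossible. Since $k$ is a power of $2$, it follows that $2^{n+3}$ divides $k$. Then $12d-k$ is an odd multiple of $2^{n+2}$, and the inequalities force $12d-k=2^{n+2}$ and $c_d=2$. In other words, $4d$ is admissible and $c_dX^d$ has leading term $2\tau^{4d}$. Together with Step 1, this shows that the leading term of $P$ has the required form.
\end{proof}

\end{document}
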